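\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\FillRad}{FillRad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}

\begin{document}

\centerline{\bf Volume bounds for the lengths of infinitely many geodesic loops}
\centerline{\bf and related results}
\vskip 0.8truecm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

{\bf Abstract.} By Gromov's systolic inequality, a closed essential Riemannian manifold $M^n$ contains a closed geodesic of length at most $c(n)\vol(M^n)^{1/n}$. Its iterates form an infinite sequence of geodesic loops at one point, with lengths controlled by the volume.

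We prove that such a sequence exists on \emph{every} closed Riemannian manifold. There is a point $p\in M^n$ such that, for each $k$, there are $k$ geodesic loops based at $p$ whose lengths are pairwise different and do not exceed $(13nk)^{n^2}\vol(M^n)^{1/n}$. This is a quantitative version of Serre's theorem in which the volume takes the place of the diameter.

We also prove that the shortest geodesic loop has length at most $6n\FillRad(M^n)\leq 3n^2\vol(M^n)^{1/n}$. The earlier constants grew at least exponentially with $n$. Both results have local versions, valid for any ball of small volume in a complete manifold.

\vskip 1truecm

\section{Introduction.}

Let $M^n$ be a closed Riemannian manifold. Nabutovsky ([N]) proved that its filling radius is at most $\frac n2\vol(M^n)^{1/n}$, and that if $M^n$ is essential, then it contains a non-contractible closed geodesic of length at most $n\vol(M^n)^{1/n}$. These are two inequalities of Gromov ([Gr]) with constants linear in $n$. The first holds for all closed manifolds, but the second says nothing about, for example, metrics on a sphere. One would like to know which geodesics are forced by small volume alone.

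Sabourau ([Sa]) showed that there is always \emph{one} geodesic loop of length at most $c(n)\vol(M^n)^{1/n}$. We show that there are infinitely many, all based at the same point, with the length of the $k$th loop bounded by $\vol(M^n)^{1/n}$ times a polynomial in $k$ that depends only on $n$. No assumption is made about topology or curvature. Bounds for an infinite sequence of loops were known in terms of the diameter ([NR]). We know of no earlier bound in terms of the volume for general manifolds of dimension at least three.

For the first loop we obtain the constant $3n^2$. Thus the passage from exponential to polynomial constants, made in [N] for essential manifolds, extends to arbitrary closed manifolds if closed geodesics are replaced by geodesic loops.

The main step is a local form of Serre's theorem: \emph{if a rational cycle in a small ball around $p$ does not bound in a much larger ball, then there are many short geodesic loops at $p$.} A filling argument then finds a point where such a cycle exists.

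Our results do not improve the constant in the systolic inequality for essential manifolds, and they say nothing about closed geodesics. We do not claim that the exponent $n^2$ or the factor $3n^2$ is optimal. Apart from standard facts of Riemannian geometry and topology, the proofs use the width estimate from [N] and four classical theorems of homotopy theory, all stated below.

\section{Results.}

\subsection{Definitions and historical context.}
Throughout, $M=M^n$ is a complete connected Riemannian manifold, $n\geq2$, and $B(p,r)$ is an open metric ball. A \emph{geodesic loop} at $p$ is a non-constant geodesic segment that begins and ends at $p$. It may have a corner at $p$. We say that $p$ \emph{has $k$ loops below $L$} if there are $k$ geodesic loops at $p$ whose lengths are pairwise different and at most $L$. As in Serre's theorem, the iterates of a closed geodesic count as different loops.

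For closed $M$, the \emph{filling radius} $\FillRad(M)$ is the infimum of $\rho$ such that the fundamental class vanishes in the $\rho$-neighbourhood of the image of the Kuratowski embedding $M\to L^\infty(M)$. The coefficients are $\Z$ if $M$ is orientable and $\Z_2$ otherwise. The \emph{Alexandrov width} $UR_{n-1}(D)$ of a compact Riemannian polyhedron $D$ is the infimum of $\rho$ such that $D$ has an open covering of multiplicity at most $n$ by sets contained in balls of radius $\rho$. Building on work of Guth ([Gu]) and Papasoglu ([P]), Nabutovsky proved in [N] that
\begin{equation}\label{N}
UR_{n-1}(D)\leq\Big(\frac{n!}{2}\Big)^{1/n}\vol(D)^{1/n},\qquad
\FillRad(M)\leq\Big(\frac{n!}{2}\Big)^{1/n}\vol(M)^{1/n}
\end{equation}
for every compact $n$-dimensional Riemannian polyhedron $D$ and every closed $M$. Note that $(n!/2)^{1/n}\leq n/2$.

Serre ([Se]) proved that any two points of a closed manifold are joined by infinitely many geodesics. Schwarz ([Sc]) bounded their lengths linearly in $k$, with a constant depending on the metric. Nabutovsky and Rotman ([NR]) proved that $k$ of them have length at most $4nk^2\diam(M)$. A bound in terms of the volume cannot hold at a prescribed point, since every geodesic loop at a pole of a long thin ellipsoid of revolution is long. So the base point has to be found as well.

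If $M$ is essential ([Gr]) or two-dimensional ([Cr]), there is a closed geodesic of length at most $c(n)\vol(M)^{1/n}$, and one can take any point on it. For general $M$, Sabourau ([Sa]) bounded the length of one geodesic loop by a multiple of the filling radius. He also showed that in the absence of short loops all balls have large volume. Rotman ([R1]) improved the constant to one of order $4^n$. In [R2] she found a short stationary net made of geodesic loops with a common vertex, but the number of loops in this net cannot be prescribed.

We use three ideas from earlier work. The first is Gromov's method of retracting a filling onto the manifold, one skeleton at a time. The second comes from [NR]: if a sufficiently long interval contains no length of a geodesic loop, then long paths can be shortened piece by piece. The third is the use of the rational homotopy of loop spaces to produce geodesics, as in [Sc] and [NR].

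The difficulty in replacing the diameter by the volume is that we have no homotopy class of $M$ to start from, only classes in a small ball. The homotopies that shorten them leave this ball, and in a larger ball the classes may disappear while new ones appear. We deal with this by considering $n$ successive enlargements of the ball at once (Lemma \ref{tower}). For the shortest loop we replace the usual fillings of simplices by the cubes of paths from Adams' cobar construction ([A]). In these cubes the lengths add instead of multiplying.

\subsection{Results.} Our main theorem is the following.

\begin{theorem}\label{main}
Let $M^n$ be a closed Riemannian manifold. There is a point $p\in M^n$ which, for every $k\geq1$, has $k$ loops below
$$(13nk)^{n^2}\vol(M^n)^{1/n}.$$
If $M^n$ is orientable, there is a point which, for every $k\geq1$, has $k$ loops below $7\big((4n+3)k\big)^{n^2}\FillRad(M^n)$.
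\end{theorem}

For $k=1$ the dependence on the dimension can be made much better.

\begin{theorem}\label{first}
Every closed Riemannian manifold $M^n$ contains a geodesic loop of length at most
$$6n\FillRad(M^n)\leq 3n^2\vol(M^n)^{1/n}.$$
\end{theorem}

A single ball of small volume is enough to produce loops.

\begin{theorem}\label{local}
Let $M^n$ be a complete Riemannian manifold, $x\in M^n$, $R>0$, and $V=\vol B(x,R)$.
\par\noindent
1. If $(13nk)^{n^2}V^{1/n}\leq R$, then some point of $B(x,R)$ has $k$ loops below $R$.
\par\noindent
2. If $18n^2V^{1/n}\leq R$, then some point of $B(x,R)$ is the base point of a geodesic loop of length at most $R/2$.
\end{theorem}

A complete non-compact manifold contains infinitely many disjoint balls of any given radius. If its volume is finite, the volumes of these balls tend to zero. Hence:

\begin{corollary}
Let $M^n$ be complete, non-compact and of finite volume. For every $k$ and every $\varepsilon>0$, some point of $M^n$ has $k$ loops below $\varepsilon$.
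\end{corollary}

\noindent{\bf Remark.} The round sphere shows that the bound in Theorem \ref{main} has to grow at least linearly in $k$. In the product of $\mathbb R^{n-1}$ and a circle of length $\varepsilon$, unit balls have volume of order $\varepsilon$, and there are only $\lfloor1/\varepsilon\rfloor$ lengths of loops below $1$. So some power of $k$ is also needed in Theorem \ref{local}.

\subsection{A simplicial description of fillings.}
The volume enters the proofs only through the following notion.

Let $D\subset M$ be a compact connected smooth $n$-dimensional submanifold, possibly with boundary, and let $d>0$. Call a smooth triangulation $K_0$ of $D$ \emph{fine} if the parametrization of each simplex by a regular Euclidean simplex with unit edges is $\frac d{2n}$-Lipschitz. Iterated barycentric subdivision makes any smooth triangulation fine.

Let $K\supset K_0$ be the complex with the same vertices whose simplices are all sets of at most $n+2$ vertices of diameter at most $d$ in $M$. Let $K'\subset K$ consist of the simplices of dimension at most $n$ with all vertices within distance $d$ of $\partial D$. If $\partial D$ is empty, so is $K'$. We fix a linear order of the vertices. The coefficients are $\Z_2$, or $\Q$ if $M$ is oriented, and $[D]$ denotes the fundamental chain of $K_0$.

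\begin{definition}
$D$ is \emph{$d$-fillable} if it has a fine triangulation such that
\begin{equation}\label{fill}
[D]=\partial c+c'
\end{equation}
for a chain $c$ in $K$ and a chain $c'$ in $K'$.
\end{definition}

\begin{lemma}\label{fillable}
{\rm(a)} If $M$ is closed and $d>2\FillRad(M)$, then $M$ is $d$-fillable.
\par\noindent
{\rm(b)} If $d>4\,UR_{n-1}(D)$, then $D$ is $d$-fillable.
\end{lemma}

\begin{proof}
(a) This is the first step in the proof of Lemma 1.2.B of [Gr]. Choose $\rho>\FillRad(M)$ and $\varepsilon>0$ with $2\rho+3\varepsilon<d$. There is a finite complex $P$, containing a smooth triangulation $K_0$ of $M$, in which $[M]$ bounds, and a map of $P$ to the $\rho$-neighbourhood of $M$ in $L^\infty(M)$ that extends the embedding. Subdivide $P$ until $K_0$ is fine and the images of all simplices have diameter less than $\varepsilon$. Send each vertex of $P$ to a vertex of $K_0$ nearest to its image. Adjacent vertices go to points at distance at most $2\rho+3\varepsilon$. We obtain a simplicial map from the $(n+1)$-skeleton of $P$ to $K$ which is the identity on $K_0$. So $[M]$ bounds in $K$.

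(b) Take an open covering of $D$ of multiplicity at most $n$ by sets of diameter at most $d/2$. Choose a fine triangulation in which the closed star of each vertex $v$ lies in a set $U(v)$ of the covering. In each set that is used choose one vertex, and let $\psi(v)$ be the vertex chosen in $U(v)$.

For a simplex $\sigma$ of $K_0$, all the sets $U(v)$, $v\in\sigma$, contain $\sigma$. So there are at most $n$ of them, and $\psi_*[D]=0$. Also, every vertex of $\psi(\sigma)$ is within $d/2$ of every point of $\sigma$, so $\sigma\cup\psi(\sigma)$ has diameter at most $d$. Therefore the prism operator
$$h[v_0,\dots,v_j]=\sum_i(-1)^i[v_0,\dots,v_i,\psi(v_i),\dots,\psi(v_j)]$$
takes values in the chains of $K$. It satisfies $\psi_*-\mathrm{id}=\partial h+h\partial$. Hence $[D]=-\partial h[D]-h\partial[D]$, and the last chain lies in $K'$.
\end{proof}

\section{Proof of Theorem \ref{main} and of the first part of Theorem \ref{local}.}

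By a \emph{path} we mean a $1$-Lipschitz map $\gamma:[0,T]\to M$, $T\geq0$. We call $|\gamma|=T$ its \emph{duration}. Two paths are close if their durations are close and they are uniformly close after being extended by constants. Concatenation is continuous and associative, and durations add. The reverse of $\gamma$ is denoted by $\bar\gamma$. Minimizing geodesics have unit speed unless stated otherwise.

Fix $p\in M$. Let $\Omega^b$ be the space of paths from $p$ to $p$ of duration at most $b$. For an open set $Y\ni p$, let $\Omega Y$ be the usual space of continuous loops in $Y$ based at $p$. Paths become such loops after rescaling to $[0,1]$.

The first lemma is a form of the standard finite-dimensional Morse theory of geodesics (cf. [Mi]).

\begin{lemma}\label{morse}
Let $b>0$.
\par\noindent
{\rm(a)} The inclusion $\Omega^b\to\Omega^{2b}$ is homotopic to a map that factors through a finite polyhedron.
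\par\noindent
{\rm(b)} Let $0\leq a<a'<b$, and assume that no geodesic loop at $p$ has length in $(a,b]$. Then there is a homotopy $H_u:\Omega^b\to\Omega^b$, $u\in[0,1]$, such that $H_0=\mathrm{id}$, $|H_u\gamma|\leq|\gamma|$ and $|H_1\gamma|\leq a'$.
\par\noindent
{\rm(c)} If no geodesic loop at $p$ has length at most $b$, then $\Omega^b$ is contractible.
\end{lemma}

\begin{proof}
Choose $N$ so that $2b/N$ is less than the injectivity radius at every point of $B(p,2b)$. For a sequence $x=(x_0,\dots,x_N)$ with $x_0=x_N=p$, put $\lambda_i(x)=\dist(x_{i-1},x_i)$ and $f(x)=N\max_i\lambda_i(x)$. The set $X=\{f<2b\}$ is a finite-dimensional manifold, and $\{f\leq b\}$ is compact. Each $x\in X$ defines a broken geodesic $\gamma_x$ of duration $f(x)$, which runs through each of its $N$ segments at constant speed in time $f(x)/N$.

Given $\gamma\in\Omega^b$, let $x_i=\gamma(i|\gamma|/N)$. Straighten each of the $N$ arcs by replacing longer and longer initial subarcs by minimizing geodesics, parametrized by the same time intervals. Then decrease the duration linearly from $|\gamma|$ to $f(x)$. This deforms $\gamma$ to $\gamma_x$ without increasing the duration. Since $\{f\leq b\}$ lies in a compact polyhedron in $X$, we obtain (a).

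To prove (b), let $a<f(x)\leq b$, and call $i$ \emph{active} if $N\lambda_i(x)=f(x)$. For active $i$ the function $\lambda_i$ is smooth near $x$. We claim that some tangent vector $v$ satisfies $d\lambda_i(v)<0$ for all active $i$.

If not, then $\sum c_i\,d\lambda_i=0$ for some $c_i\geq0$, not all zero, that vanish for inactive $i$. By the first variation formula, at each interior vertex $x_i$ the incoming unit tangent multiplied by $c_i$ equals the outgoing unit tangent multiplied by $c_{i+1}$. Hence all $c_i$ are equal and positive, all indices are active, and there are no corners. So $\gamma_x$ is a geodesic loop of length $f(x)$, contrary to the assumption.

The condition on $v$ is convex, and it persists at nearby points. A partition of unity gives a smooth compactly supported vector field along which $f$ does not increase on $\{f\leq b\}$ and decreases at a uniform rate on $\{a'\leq f\leq b\}$. Its flow completes the homotopy.

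For (c), apply (b) with $a=0$ and $a'$ less than the injectivity radius at $p$. Then straighten each loop as above with $N=1$, and decrease the duration to zero.
\end{proof}

The next lemma says that one gap in the set of lengths of loops, of size comparable to $r$, controls the loop space of $B(p,r)$ in all degrees at once.

\begin{lemma}\label{gap}
Let $r>0$, $a\geq0$ and $b=a+(4n+3)r$. Assume that no geodesic loop at $p$ has length in $(a,b]$. Then the image of
$$H_*(\Omega B(p,r);\Q)\longrightarrow H_*(\Omega B(p,b);\Q)$$
is finite-dimensional.
\end{lemma}

\begin{proof}
Put $c=a+(2n+2)r$. We show that every family of loops in $B(p,r)$, parametrized by a finite polyhedron $P$, is homotopic in $\Omega B(p,b)$ to a family in $\Omega^c$. Since loops in $\Omega^{2c}$ stay in $B(p,b)$, the lemma then follows from Lemma \ref{morse}(a).

After a small homotopy, the family consists of broken geodesics
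$$\sigma_1(y)\sigma_2(y)\cdots\sigma_m(y),\qquad y\in P,$$
where the segments $\sigma_j(y)$ depend continuously on $y$ and have length at most $r/2$. Their endpoints lie in a compact set $C\subset B(p,r)$.

Triangulate $M$ so that the simplices near $C$ are very small. For $i=0,\dots,n$ consider the open stars, in the barycentric subdivision, of the barycentres of the $i$-dimensional simplices. Let $U_i$ be the union of those that meet $C$. For fixed $i$ these stars are disjoint, and $U_0,\dots,U_n$ cover $C$. Choose a point in each star and a minimizing geodesic from $p$ to this point. Continuing it by the short geodesic to $x$, we obtain paths $e_i(x)$ from $p$ to $x$ that depend continuously on $x\in U_i$. If the simplices are small enough, then $|e_i(x)|\leq r$. Choose continuous functions $\chi_i:C\to[0,1]$, supported in $U_i$, with $\max_i\chi_i=1$.

Let $H_u$ be the homotopy from Lemma \ref{morse}(b), with $a'=a+r/2$. Let $\gamma$ be a path from $p$ to $x\in C\cap U_i$ with $|\gamma|\leq b-r$, and write $e=e_i(x)$. We define a deformation $S_i^u\gamma$, $u\in[0,1]$, with fixed endpoints. For $u\leq\frac12$, append to $\gamma$ a longer and longer terminal part of $e$, traversed backwards and then forwards, so that $S_i^{1/2}\gamma=\gamma\bar ee$. For $u\geq\frac12$, put $S_i^u\gamma=H_{2u-1}(\gamma\bar e)\,e$. Then
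\begin{equation}\label{S}
S_i^0\gamma=\gamma,\qquad |S_i^u\gamma|\leq|\gamma|+2r,\qquad |S_i^1\gamma|\leq a+\tfrac32r.
\end{equation}
Set $S_i\gamma=S_i^{\chi_i(x)}\gamma$, and $S_i\gamma=\gamma$ if $x\in C\setminus U_i$. This is continuous in $\gamma$.

Now let $\gamma$ be any path from $p$ to $x\in C$ with $|\gamma|\leq c$, and put $S\gamma=S_n\cdots S_1S_0\gamma$. This is defined, because by (\ref{S}) each $S_i$ is applied to a path of duration at most $c+2nr=b-r$. For at least one $i$ we have $\chi_i(x)=1$. After that step the duration is at most $a+\frac32r$, and at most $n$ steps remain. Hence
$$|S\gamma|\leq a+\tfrac32r+2nr=c-\tfrac r2 .$$
The map $S$ is homotopic to the identity, with fixed endpoints, through paths of duration at most $b+r$. These paths join $p$ to points of $B(p,r)$, so they stay within distance $(b+2r)/2<b$ of $p$.

Finally, let $\beta_0(y)$ be the trivial path, and define $\beta_j(y)=S\big(\beta_{j-1}(y)\sigma_j(y)\big)$. By induction $|\beta_j(y)|\leq c-r/2$, so every step is defined. The families $\beta_j\sigma_{j+1}\cdots\sigma_m$, $j=0,\dots,m$, are all homotopic in $\Omega B(p,b)$. The first is the given family, and the last lies in $\Omega^c$.
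\end{proof}

We need the following classical facts.
\begin{itemize}
\item[(T1)] The homotopy groups of a simply connected finite complex are finitely generated ([Se]).
\item[(T2)] For odd $j\geq3$, the algebra $H^*(\Omega S^j;\Q)$ is a polynomial algebra on one generator of degree $j-1$ ([Se]).
\item[(T3)] The rational Hurewicz homomorphism of a loop space is injective in positive degrees ([MM], Appendix).
\item[(T4)] If $Z$ is a simply connected finite complex, then $H^*(Z;\Q)$ is the cohomology algebra of a free graded commutative differential algebra with $\mathrm{rank}\,\pi_j(Z)$ generators in each degree $j$. This is Sullivan's minimal model (see [FHT]).
\end{itemize}

\begin{definition}
An inclusion $Y\subset Y'$ of connected open neighbourhoods of $p$ is \emph{tame} if the image of $\pi_1(Y)$ in $\pi_1(Y')$ is finite, and for every odd $j\geq3$ the image of $\pi_j(Y)$ in $\pi_j(Y')$ is a torsion group.
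\end{definition}

\begin{lemma}\label{tame}
If the image of $H_*(\Omega Y;\Q)$ in $H_*(\Omega Y';\Q)$ is finite-dimensional, then $Y\subset Y'$ is tame.
\end{lemma}

\begin{proof}
In degree zero the assumption says that the image of $\pi_1(Y)$ is finite. Suppose that $j\geq 3$ is odd and that $g:S^j\to Y$ has infinite order in $\pi_j(Y')$. By (T3), some class $u\in H^{j-1}(\Omega Y';\Q)$ is non-zero on the adjoint sphere $S^{j-1}\to\Omega Y'$. So its pullback under the loop map $\Omega S^j\to\Omega Y\to\Omega Y'$ is non-zero. By (T2), the pullbacks of all powers of $u$ are non-zero. Hence $\Omega Y\to\Omega Y'$ is non-zero on rational homology in infinitely many degrees, a contradiction.
\end{proof}

A tame inclusion need not kill homology. For example, the inclusions $\mathbb{CP}^j\subset\mathbb{CP}^{j+1}$ have the two properties in the definition. But a long sequence of tame inclusions does kill homology, because the dimension is bounded.

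\begin{lemma}\label{tower}
Let $Y_0\subset Y_1\subset\dots\subset Y_n$ be tame inclusions of open subsets of $M^n$. Then $H_s(Y_0;\Q)\to H_s(Y_n;\Q)$ is zero for all $s>0$.
\end{lemma}

\begin{proof}
Suppose that a class $z\in H_s(Y_0;\Q)$ has non-zero image. Then $1\leq s\leq n$, and some $u\in H^s(Y_n;\Q)$ is non-zero on $z$. The class $z$ comes from a finite connected complex $Q$ mapped to $Y_0$. The kernel of $\pi_1(Q)\to\pi_1(Y_1)$ has finite index. Let $\hat Q$ be the corresponding finite covering. Since $H_s(\hat Q;\Q)\to H_s(Q;\Q)$ is onto, the pullback of $u$ to $\hat Q$ is non-zero.

We construct finite simply connected complexes $\hat Q\subset Z_1\subset\dots\subset Z_n$ and maps $Z_i\to Y_i$, each extending the previous one. To obtain $Z_1$, attach $2$-cells to $\hat Q$ along a finite set of generators of its fundamental group. These are trivial in $Y_1$, so the map extends.

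Let $2\leq i\leq n$. The group $\pi_{2i-1}(Z_{i-1})$ is finitely generated by (T1), and its image in $\pi_{2i-1}(Y_i)$ is torsion. So the kernel is finitely generated and has finite index. Attach $2i$-cells along generators of the kernel, and extend the map to the resulting complex $Z_i$. Then $\pi_{2i-1}(Z_i)$ is finite, and the lower homotopy groups are unchanged.

Thus $\pi_j(Z_n)$ is finite for all odd $j\leq2n-1$. By (T4), the minimal model of $Z_n$ has no non-zero elements of odd degree less than $2n$. The pullback of $u$ to $Z_n$ is non-zero, since it is non-zero on $\hat Q$. So $s$ is even, and this pullback is represented by a non-zero polynomial $w$ in generators of even degree.

Let $m$ be the least integer with $ms>n$. Then $ms\leq2n$. The polynomial $w^m$ is non-zero. It is not a coboundary, because the model vanishes in the odd degree $ms-1$. Hence $u^m\neq0$. This is impossible, since $Y_n$ is an $n$-dimensional manifold and $ms>n$.
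\end{proof}

We can now prove the local form of Serre's theorem.

\begin{proposition}\label{serre}
Assume that $p$ does not have $k$ loops below $L$. Let $\lambda=\big((4n+3)k\big)^n$ and $0<r\leq L/\lambda$. Then every rational cycle of positive dimension in $B(p,r)$ bounds in $B(p,\lambda r)$.
\end{proposition}

\begin{proof}
Put $A=(4n+3)k$, and let $0<t\leq L/A$. Divide $(0,At]$ into $k$ half-open intervals of length $(4n+3)t$. At most $k-1$ numbers in $(0,L]$ are lengths of geodesic loops at $p$, so one of these intervals contains none. By Lemmas \ref{gap} and \ref{tame}, the inclusion $B(p,t)\subset B(p,At)$ is tame. Now apply Lemma \ref{tower} to the balls $Y_i=B(p,A^ir)$.
\end{proof}

It remains to find the base point.

\begin{proposition}\label{point}
Assume that $M$ is oriented and that $D$ is $d$-fillable over $\Q$. Put $L_k=3\big((4n+3)k\big)^{n^2}d$.
\par\noindent
{\rm(a)} If $D=M$, then there is a point which has $k$ loops below $L_k$ for every $k$.
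\par\noindent
{\rm(b)} If some $x\in D$ is at distance at least $L_k/2$ from $\partial D$, then some point of $D$ has $k$ loops below $L_k$.
\end{proposition}

\begin{proof}
We define a chain map $\varphi$ from a subcomplex of $K$ to the rational singular chains of $M$. On $K_0$ it is given by the triangulation. Every other edge goes to a minimizing geodesic. We continue by induction on the dimension. Let $\sigma\notin K_0$ have dimension at least $2$ and first vertex $v_\sigma$. Suppose that $\varphi$ is defined on all facets of $\sigma$ and that $\varphi(\partial\sigma)$ bounds in $M$. Let $R_\sigma$ be the infimum of the radii of the balls centred at $v_\sigma$ in which this cycle bounds, and choose a filling $\varphi(\sigma)$ in $B(v_\sigma,R_\sigma+d)$. Otherwise leave $\varphi(\sigma)$ undefined. The construction does not depend on $k$.

\smallskip
\emph{Claim. Assume that a vertex $p$ does not have $k$ loops below $L_k$, and let $\lambda=((4n+3)k)^n$. Then $\varphi$ is defined on every simplex of $K$ whose vertices are within distance $d$ of $p$. If such a simplex has dimension at most $n$, its image lies in $B(p,L_k/\lambda)$.}
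\smallskip

Put $r_1=2d$ and $r_j=\lambda r_{j-1}+3d$. Since $\lambda\geq4$,
$$r_1<\dots<r_n\leq\lambda^{n-1}d\Big(2+\frac3{\lambda-1}\Big)\leq3\lambda^{n-1}d=L_k/\lambda .$$
We show by induction on $j\leq n+1$ that the image of a $j$-simplex $\sigma$ as in the claim is defined and lies in $B(p,r_j)$. This is clear for edges and for simplices of $K_0$. In the remaining cases $\varphi(\partial\sigma)$ is a cycle of positive dimension in $B(p,r_{j-1})$. By Proposition \ref{serre} it bounds in $B(p,\lambda r_{j-1})$. So $\varphi(\sigma)$ is defined and $R_\sigma\leq\lambda r_{j-1}+d$. Hence $\varphi(\sigma)$ lies in $B(p,\lambda r_{j-1}+3d)$. The claim is proved.

In case (a), $\varphi$ cannot be defined on all of $K$. Otherwise (\ref{fill}) would show that the fundamental cycle of $M$ bounds in $M$. Take a simplex on which $\varphi$ is undefined, and let $p$ be one of its vertices. By the claim, $p$ has $k$ loops below $L_k$ for every $k$.

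In case (b), suppose that no vertex has $k$ loops below $L_k$. By the claim, $\varphi$ is defined on all of $K$. Moreover $\varphi(c')$ lies within distance $d+L_k/\lambda<L_k/2$ of $\partial D$, so it avoids $x$. Then (\ref{fill}) shows that $[D]$ is zero in $H_n(M,M\setminus\{x\};\Q)$. But $x$ is an interior point of $D$, so $[D]$ generates this group.
\end{proof}

In the next two proofs we use the inequality
\begin{equation}\label{num}
12n\big((4n+3)k\big)^{n^2}\leq(13nk)^{n^2}\qquad(n\geq2).
\end{equation}
It follows from $4n+3\leq\frac{11}2n$ and $12n\leq(26/11)^{n^2}$.

\begin{proof}[Proof of Theorem \ref{main}]
If $M$ is orientable, apply Lemma \ref{fillable}(a) and Proposition \ref{point}(a) with $d=\frac73\FillRad(M)$. This gives the second assertion.

In general, let $\hat M$ be $M$ if $M$ is orientable, and its orientation double covering otherwise. By (\ref{N}),
$$\FillRad(\hat M)\leq(n!)^{1/n}\vol(M)^{1/n}\leq n\vol(M)^{1/n}.$$
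Geodesic loops at a point of $\hat M$ project to geodesic loops of the same lengths at its image. So the first assertion follows from the second and (\ref{num}).
\end{proof}

\begin{proof}[Proof of the first part of Theorem \ref{local}]
Let $\hat M$ be as above, and let $\hat x$ be a lift of $x$. The ball $B(\hat x,R)$ has volume at most $2V$. Choose a compact connected smooth domain $D$ with $B(\hat x,R/2)\subset D\subset B(\hat x,R)$. Distances in $\hat M$ do not exceed the intrinsic distances in $D$. So (\ref{N}) and Lemma \ref{fillable}(b) show that $D$ is $d$-fillable for $d=4nV^{1/n}$. By (\ref{num}), $L_k\leq R$. Apply Proposition \ref{point}(b) and project the loops to $M$.
\end{proof}

\section{The shortest geodesic loop.}

In the proof of Proposition \ref{point}, each dimension multiplies the size of the fillings by a constant. When there are no short loops at all, this can be avoided by filling cubes of paths instead of simplices. In this section the coefficients are $\Z_2$.

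\begin{proposition}\label{cobar}
Assume that $D$ is $d$-fillable, and that either $D=M$ or some $x\in D$ is at distance at least $3nd$ from $\partial D$. Then there is a geodesic loop of length at most $3nd$ based at a point of $D$.
\end{proposition}

\begin{proof}
If $D=M$, let $x$ be any point. Suppose that there is no such loop.

\smallskip
\emph{Step 1: cubes of paths.} To each simplex $\sigma=(v_0<\dots<v_j)$ of $K$ with $j\geq1$ we assign a continuous family $\Gamma_\sigma(t)$, $t\in[0,1]^{j-1}$, of paths from $v_0$ to $v_j$. Write $\partial_i\sigma$ for the facet opposite to $v_i$. We require that
\begin{itemize}
\item[(i)] if $t_i=0$, then $\Gamma_\sigma(t)=\Gamma_{\partial_i\sigma}(t_1,\dots,t_{i-1},t_{i+1},\dots,t_{j-1})$;
\item[(ii)] if $t_i=1$, then $\Gamma_\sigma(t)=\Gamma_{(v_0,\dots,v_i)}(t_1,\dots,t_{i-1})\,\Gamma_{(v_i,\dots,v_j)}(t_{i+1},\dots,t_{j-1})$;
\item[(iii)] $|\Gamma_\sigma(t)|\leq(3j-2)d$.
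\end{itemize}

For a simplex of $K_0$ we use its affine coordinates. Put $t_j=1$, $y_0=v_0$ and $y_i=(1-t_i)y_{i-1}+t_iv_i$. Let $\Gamma_\sigma(t)$ be the broken line $y_0y_1\dots y_j$, with the $i$th segment traversed in time $t_id/(2n)$. It is $1$-Lipschitz because $K_0$ is fine, and it satisfies (i)--(iii). To every other edge we assign a minimizing geodesic.

Let $\sigma\notin K_0$, $2\leq j\leq n+1$, and assume that the families are defined in lower dimensions. Conditions (i) and (ii) prescribe $\Gamma_\sigma$ on the boundary of the cube. These prescriptions agree where two faces meet, by induction and the associativity of concatenation. The prescribed paths $\gamma$ have duration at most $(3j-4)d$, since
$$(3i-2)+(3(j-i)-2)=3j-4 .$$
Let $e$ be a minimizing geodesic from $v_0$ to $v_j$. The loops $\gamma\bar e$ at $v_0$ have duration at most $(3j-3)d\leq3nd$. By Lemma \ref{morse}(c), this family of loops contracts to the trivial path through loops of duration at most $(3j-3)d$. So we can deform $\gamma$ first to $\gamma\bar ee$ and then to $e$, continuously in $\gamma$ and through paths of duration at most $(3j-2)d$. The cube is a cone over its boundary, so this null-homotopy is the required extension.

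\smallskip
\emph{Step 2: a cell complex.} Since $v_0\neq v_j$, the durations are positive. Therefore
$$E_\sigma=\{(t,s):t\in[0,1]^{j-1},\ 0\leq s\leq|\Gamma_\sigma(t)|\}$$
is a $j$-dimensional ball. We build a CW complex $W$ with the same vertices as $K$ and with one cell $E_\sigma$ for each simplex $\sigma$ of positive dimension. Regard the characteristic map of $E_\sigma$ as a family of parametrized curves in $W$, indexed by $t$. The cell is attached by requiring that these curves begin at $v_0$, end at $v_j$, and satisfy the analogues of (i) and (ii). The formula $(t,s)\mapsto\Gamma_\sigma(t)(s)$ defines a continuous map $F:W\to M$.

We compute the cellular boundary of $E_\sigma$ for $j\geq2$. For $0<i<j$, the part of $\partial E_\sigma$ over the face $t_i=0$ covers the cell of $\partial_i\sigma$ exactly once. The part over the face $t_i=1$ consists of two pieces. They are mapped to the closed cells of $(v_0,\dots,v_i)$ and $(v_i,\dots,v_j)$. The first of these cells has dimension $j-1$ only if $i=j-1$. It is then the cell of $\partial_j\sigma$, and it is covered once. The second has dimension $j-1$ only if $i=1$. It is then the cell of $\partial_0\sigma$, and it is covered once. Thus $\sigma\mapsto E_\sigma$ identifies the mod $2$ chain complex of $K$ with the cellular chain complex of $W$.

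\smallskip
\emph{Step 3: the contradiction.} Let $W_0$ and $W'$ be the subcomplexes of $W$ that correspond to $K_0$ and $K'$. For $\sigma\in K_0$, the map $F$ sends $E_\sigma$ to $\sigma$ and $\partial E_\sigma$ to $\partial\sigma$. An interior point of $\sigma$ has exactly one preimage, lying on the last segment of a broken line. So $F:W_0\to D$ induces the identity on mod $2$ cellular chains.

By (iii), $F(W')$ lies within distance $d+(3n-2)d<3nd$ of $\partial D$, so it avoids $x$. Hence $F$ induces a homomorphism
$$H_n(W,W';\Z_2)\longrightarrow H_n(M,M\setminus\{x\};\Z_2),$$
which sends the class of the relative cycle $[D]$ to the generator. But this class is zero by (\ref{fill}), a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{first}]
By Lemma \ref{fillable}(a) and Proposition \ref{cobar}, for every $d>2\FillRad(M)$ there is a geodesic loop of length at most $3nd$. Every geodesic loop is at least twice as long as the injectivity radius of $M$. So, as $d\to2\FillRad(M)$, a subsequence of these loops converges to a geodesic loop of length at most $6n\FillRad(M)$. The bound in terms of the volume follows from (\ref{N}).
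\end{proof}

\begin{proof}[Proof of the second part of Theorem \ref{local}]
Choose a compact connected smooth domain $D$ with $B(x,R/2)\subset D\subset B(x,R)$. By (\ref{N}) and Lemma \ref{fillable}(b), it is $d$-fillable for $d=3nV^{1/n}$. Since $3nd\leq R/2$, Proposition \ref{cobar} applies.
\end{proof}

\noindent{\bf Remark.} The exponent $n^2$ in Theorem \ref{main} is the product of the $n$ enlargements in Lemma \ref{tower} and the $n$ stages of the filling in Proposition \ref{point}. Each enlargement costs a factor of order $nk$. We do not know whether the theorem holds with a bound of the form $c(n)\,k\vol(M^n)^{1/n}$, as it does for essential manifolds.

\end{document}
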